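# The Liouville exponent for mixed local, nonlocal and anisotropic diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exponent that separates existence from nonexistence of positive entire solutions of $Lu=u^p$, where $L$ is a finite sum of classical or fractional Laplacians acting on groups of variables. No boundedness, decay, symmetry or finite energy is assumed. In particular, for $n>2s$ and $p>1$, the equation $-\Delta u+(-\Delta)^su=u^p$ has a positive solution in $\mathbb R^n$ if and only if $p>\frac{n+2s}{n-2s}$. This proves a conjecture of Barrios, Del Pezzo and Quaas, and also settles its endpoint.

## 1. Introduction

### Known results

Gidas and Spruck [GS] proved that $-\Delta u=u^p$ has no positive solution in $\mathbb R^n$ for $1<p<\frac{n+2}{n-2}$. The analogue for $(-\Delta)^s$ is proved using conformal invariance [CLO, Li, CLL]. Mixed operators have no such invariance. The two basic examples are
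$$L=\sum_{k=1}^m a_k(-\Delta)^{s_k},\qquad m\ge2,\quad a_k>0,\quad 0<s_1<\dots<s_m\le1, \tag{1}$$
and the operator $(-\Delta_x)^\alpha-\Delta_y$ on $\mathbb R^N\times\mathbb R^M$ studied by Felmer and Wang [FW].

Write $p_s=\frac{n+2s}{n-2s}$. For (1) with $n\ge3$, Barrios, Del Pezzo and Quaas [BDQ] constructed solutions for $p_{s_1}<p<p_{s_m}$. They conjectured that there is no positive solution for $1<p<p_{s_1}$, without any integrability assumption.

The best unconditional nonexistence results reach only the Serrin exponent $\frac{n}{n-2s_1}$. See Guo, Li and Xie [GLX] for $-\Delta+(-\Delta)^s$, and Del Pezzo, Pichucho and Quaas [DPQ] for finite sums. For the Felmer–Wang operator I know of no unconditional result beyond the Serrin exponent.

The Lane–Emden conjecture for systems was recently proved by OpenAI [O] and extended to $(-\Delta)^s$ by Mei and Wei [MW]. Hu, Long and Zou [HLZ] extended it to radial kernels comparable to a single Riesz kernel. The Green functions of the mixed operators above are not of this kind.

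### New results

Let $L$ have the symbol
$$\psi(\xi)=\sum_{k=1}^m\Big(\sum_{i=1}^n b_{ki}\xi_i^2\Big)^{s_k},\qquad 0<s_k\le1 .$$
The matrix $b$ is assumed *admissible*: $b_{ki}\ge0$, and for each $i$ some $b_{ki}$ is positive. Put
$$\sigma_i=\min\{s_k:b_{ki}>0\},\qquad Q=\sum_i\frac1{\sigma_i},\qquad p_c=\frac{Q+2}{Q-2},$$
with $p_c=\infty$ if $Q\le2$. Call $L$ *homogeneous* if $s_k=\sigma_i$ whenever $b_{ki}>0$.

Let $\nu$ be the Lévy measure of $L$. A *solution* is a function $0\le u\in L^\infty_{\rm loc}(\mathbb R^n)$ such that $\int_{|z|>1}u(\cdot+z)\,\nu(dz)$ is locally integrable and $Lu=u^p$ in distributions. This includes all nonnegative pointwise $C^2$ solutions, since for them the equation bounds the tail integral locally.

**Theorem.** Let $n\ge1$ and $1<p<\infty$.

* **(a)** If $p<p_c$, the only solution is $u=0$.
* **(b)** If $L$ has the form (1), the same holds for $p=p_c$.
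* **(c)** If $p>p_c$, or if $p=p_c$ and $L$ is homogeneous, then for every small $A>0$ there is a positive Lipschitz solution with $\max u=A$.

**Corollary.**

1. For (1), a positive solution exists if and only if $n>2s_1$ and $p>p_{s_1}$.
2. For $L=\sum_j(-\Delta_{x_j})^{s_j}$ on $\prod_j\mathbb R^{n_j}$, a positive solution exists if and only if $p\ge p_c$, where $Q=\sum_j n_j/s_j$. For the Felmer–Wang operator this reads $p\ge\frac{N+\alpha(M+2)}{N+\alpha(M-2)}$.

The only case the Theorem leaves open is $p=p_c$ for operators that are neither homogeneous nor of the form (1).

### Method

Felmer and Wang treat their operator one direction at a time. They factor its heat kernel, and they compare a solution with its reflections in each variable separately. We use a similar factorization for a problem they do not consider. The heat kernel of $L$ is an average of products of one-dimensional Gaussians, and reflection in each coordinate gives one integral inequality. A weighted sum of these inequalities proves (a).

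Since solutions need not decay, we use a reflection comparison on the intervals of superlevel sets. The unweighted form of this comparison is the interval-pair inequality of [O], a relative of continuous Steiner symmetrization [Br]. We prove a version with convex weights. It handles intervals of every length, so it needs no averaging over directions, which anisotropy would forbid.

For (b) we use this inequality twice, on $\mathbb R^n$ and on the cylinder, together with a blow-up analysis in the manner of Schoen (see [JLX] for the nonlocal version).

**Notation.** We write $f=u^p$, $f(A)=\int_Af$, $a\wedge b=\min(a,b)$, $\langle z\rangle=1+|z|$, and $\|u\|_{r,\rm ul}=\sup_{x}\|u\|_{L^r(B_1(x))}$. Set
$$\gamma_0=\frac p{p-1},\qquad \kappa=2-Q\,\frac{p-1}{p+1}.$$
Then $\kappa$ has the sign of $p_c-p$. Unless indicated otherwise, constants in Sections 2–5 are independent of $u$ and uniform for $b$ in compact sets of admissible matrices.

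## 2. The heat kernel and a universal bound

For $\tau\in[0,\infty)^n$ let $g_\tau$ be the product Gaussian with Fourier transform $e^{-\sum\tau_i\xi_i^2}$, and let $|\tau|=\sum\tau_i$. Let $S^k$ be independent subordinators with $\mathbb Ee^{-\lambda S^k_t}=e^{-t\lambda^{s_k}}$, and put $T_t=\sum_kS_t^k\,(b_{k1},\dots,b_{kn})$. The heat kernel, semigroup and Green function of $L$ are
$$H_t=\mathbb E\,g_{T_t},\qquad P_tv=H_t*v,\qquad G=\int_0^\infty H_t\,dt .$$

Thus $H_t$ is positive, and is even and nonincreasing in each $|z_i|$. Also $\|\partial_iH_t\|_1\le C\,\mathbb E\,T_{t,i}^{-1/2}\le C_t$. By Fourier inversion and Scheffé's lemma, $H_t$ depends continuously on $b$, both uniformly and in $L^1$.

**Lemma 1.** There is a probability measure $\pi$ on $\mathbb R^n$ such that, for $0<t\le t'\le2t$,
$$H_t\le CH_{t'},\qquad |z_i\partial_iH_t|\le C\,\mathbb Eg_{2T_t}\le CH_{2t}, \tag{2}$$
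$$H_t\mathbf 1_{|z|\ge1}\le C\,\mathbb E\big[(1\wedge|T_t|)g_{2T_t}\big]\le Ct\,\pi*H_{2t}. \tag{3}$$

*Proof.* The kernel $H_t$ is a convolution of $m$ linear images of isotropic stable laws. By scaling and radial monotonicity, each factor at time $t$ is at most $C$ times the same factor at time $t'$. The function $\mathbb Eg_{2T_t}$ is the convolution of these factors at the times $2^{s_k}t$. Since $|z_i\partial_ig_\tau|\le Cg_{2\tau}$, we obtain (2).

The first inequality in (3) follows from $g_\tau(z)\le Cg_{2\tau}(z)e^{-|z|^2/8|\tau|}$. For the second, use
$$1\wedge|T_t|\le Ct+\sum_{r\le t}1\wedge|T_r-T_{r-}|.$$
If $\nu_T$ is the Lévy measure of $T$, the Mecke formula for its jumps gives
$$\mathbb E\big[(1\wedge|T_t|)g_{2T_t}\big]\le t\Big(C\delta_0+\int(1\wedge|\tau|)\,g_{2\tau}\,\nu_T(d\tau)\Big)*\mathbb Eg_{2T_t}.$$
The measure in parentheses has bounded mass. Normalize it and apply (2). ∎

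**Lemma 2.** After modification on a null set, every solution satisfies
$$u=P_tu+\int_0^tP_rf\,dr=G*f, \tag{4}$$
$$P_tu\le Ct^{1-\gamma_0},\qquad P_tf\le Ct^{-\gamma_0}. \tag{5}$$
In particular $\|f\|_{1,\rm ul}\le C$. Bounded solutions are globally Lipschitz.

*Proof.* This is the Fujita–Weissler argument. The mollifications satisfy $Lu_\varepsilon=f_\varepsilon\ge u_\varepsilon^p$ pointwise, and the tail integral of $u_\varepsilon$ is locally bounded. Let $X$ be the Lévy process generated by $-L$. By Itô's formula,
$$u_\varepsilon(x+X_t)+\int_0^tf_\varepsilon(x+X_r)\,dr$$
is a nonnegative local martingale, hence a supermartingale. So $y(t)=P_tu_\varepsilon(x)$ is finite, and Jensen's inequality gives
$$y(t)-y(t')\ge\int_t^{t'}P_rf_\varepsilon(x)\,dr\ge\int_t^{t'}y^p\qquad(t<t').$$
Hence $y(t)\le((p-1)t)^{-1/(p-1)}$. Taking $t'=2t$ and using (2) and Fatou's lemma proves (5).

It follows that $u_\varepsilon$ and its derivatives are bounded, so the local martingale is a martingale. Letting $\varepsilon\to0$ and then $t\to\infty$ gives (4).

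If $u$ is bounded and $d=\|u(\cdot+z)-u\|_\infty$, then (4) gives $d\le C_t|z|\|u\|_\infty+tp\|u\|_\infty^{p-1}d$. Choose $t$ small. ∎

**Scaling.** Let $D_Rx=(R^{1/\sigma_i}x_i)_i$. The function $R^{2/(p-1)}u(x_0+D_Rx)$ solves the equation with coefficients $b_{ki}R^{2/s_k-2/\sigma_i}$. For $R\ge1$ these lie in a compact set of admissible matrices. Therefore
$$f(x_0+D_RB_1)\le CR^{Q-2\gamma_0}\qquad(R\ge1). \tag{6}$$

If $Q\le2$, this forces $u=0$. So assume $Q>2$. Since $\psi\ge c\sum|\xi_i|^{2\sigma_i}$ for some $c=c(b)>0$, we have $e^{-\psi}/\psi\in L^1$. Splitting the integral for $G$ at $t=1$ then shows that $G\in L^1+C_0$.

For $0\le h\in L^1\cap L^\infty$ define
$$\mathcal E(h)=\langle h,G*h\rangle,\qquad \mathcal E_i(h)=\langle h,(G+z_i\partial_iG)*h\rangle,\qquad \mathcal N=\sum_i\frac{\mathcal E_i}{\sigma_i}-2\mathcal E .$$
The Fourier transform of $\partial_i(z_iH_t)$ is $t\,\xi_i\partial_i\psi\,e^{-t\psi}$. Put $Z=\sum\sigma_i^{-1}\xi_i\partial_i$ and absorb $(2\pi)^{-n}$ into $d\xi$. Integrating in $t$, which (2) permits, gives
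$$\mathcal E(h)=\int\frac{|\hat h|^2}{\psi}\,d\xi,\qquad \mathcal N(h)=\int\frac{Z\psi-2\psi}{\psi^2}|\hat h|^2d\xi\ge0. \tag{7}$$
The sign follows from
$$Z\psi-2\psi=2\sum_{k,i}\Big(\frac{s_k}{\sigma_i}-1\Big)\Big(\sum_jb_{kj}\xi_j^2\Big)^{s_k-1}b_{ki}\xi_i^2\ge0. \tag{8}$$

## 3. A reflection inequality with convex weights

In this section $z=t-t'$ and $\bar t=(t+t')/2$.

Let $V>0$ be convex on $\mathbb R$ with $|V'|\le\varepsilon V$. For bounded intervals $I=(a,b)$ and $J=(a',b')$, set
$$S_z=\{\bar t:\ \bar t+z/2\in I,\ \bar t-z/2\in J\},\qquad W(z)=\int_{S_z}V,$$
$$\mathcal B_\rho(I,J)=\frac{|I|}2\sum_{t\in\partial I}\int_J\mathbf 1_{|z|<\rho}V(\bar t)\,dt'+\frac{|J|}2\sum_{t'\in\partial J}\int_I\mathbf 1_{|z|<\rho}V(\bar t)\,dt .$$

**Lemma 3.** For every $\rho>0$,
$$\mathcal B_\rho(I,J)\ge(2-\varepsilon\rho)\int_{-\rho}^\rho W-(1+\varepsilon\rho)\,\rho\,\big(W(\rho)+W(-\rho)\big).$$

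*Proof.* We may assume that the polygon $P=(I\times J)\cap\{|z|<\rho\}$ is nonempty. Replace $I$ by $I\cap(a'-\rho,b'+\rho)$ and $J$ by $J\cap(a-\rho,b+\rho)$. This leaves $W$ unchanged on $[-\rho,\rho]$. It does not increase $\mathcal B_\rho$, because a moved endpoint contributes zero. So we may assume that $\alpha=a-a'$ and $\alpha'=b-b'$ lie in $[-\rho,\rho]$.

Let $c,c'$ be the midpoints of $I,J$. Put $\bar c=(c+c')/2$ and $d=c-c'\in[-\rho,\rho]$. The divergence theorem on $P$, applied to the field $V(\bar t)\,(t-c,\,t'-c')$, gives
$$\mathcal B_\rho=2\int_{-\rho}^\rho W-\rho\big(W(\rho)+W(-\rho)\big)+\iint_PV'(\bar t)(\bar t-\bar c)+d\,\big(W(\rho)-W(-\rho)\big).$$

When nonempty, the slice is
$$S_z=\Big(\tfrac{a+a'+|\alpha-z|}2,\ \tfrac{b+b'-|\alpha'-z|}2\Big).$$
Its midpoint $c_z$ satisfies $|c_z-\bar c|\le\rho/2$. Convexity gives $\int_{S_z}V'(\bar t)(\bar t-c_z)\,d\bar t\ge0$. So the third term is at least $-\varepsilon\rho\int_{-\rho}^\rho W$.

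The last term compares a slice with its reflection. By symmetry assume $d\ge0$. We have $|S_{\pm\rho}|=\big(\frac{|I|+|J|}2-\rho\pm d\big)_+$, so $S_\rho$ contains a translate of $S_{-\rho}$ by at most $\rho$. Hence $W(\rho)\ge e^{-\varepsilon\rho}W(-\rho)$, and the last term is at least $-\varepsilon\rho^2W(-\rho)$. ∎

Now let $Y$ be a $\sigma$-finite measure space. Let $K(z,y,y')\ge0$ be symmetric in $(y,y')$ and even in $z$. For almost every $(y,y')$, assume that it is $C^1$ on $z>0$ and decreases to $0$. Write $K'=\partial_zK$ and
$$K^\sharp(z)=\int_{|z|}^\infty(1\wedge\varepsilon\rho)|K'(\rho)|\,d\rho+(1\wedge\varepsilon|z|)\,|zK'(z)| .$$

Let $v\ge0$ be measurable on $\mathbb R\times Y$ and continuous in $t$. Given $t_*\in\mathbb R$ and a measurable $\Psi>0$ on $Y$, put
$$\phi(t)=e^{-\varepsilon|t-t_*|/(p+1)},\qquad \Phi=\phi^{p+1}\Psi,$$
$$d\mathfrak m=\big(\Phi(t,y)\wedge\Phi(t',y')\big)\,v^p(t,y)\,v^p(t',y')\,dt\,dy\,dt'dy'.$$

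**Proposition 4.** Suppose that, for a constant $\varrho\ge0$ and all $(t,y)$,
$$\int K(t-t',y,y')\,v^p(t',y')\,dt'dy'\le v(t,y)+\varrho/\phi(t).$$
Suppose also that $\int(K+|zK'|)\,d\mathfrak m$, $\int\Phi v^{p+1}$ and $\int\Psi(\phi v)^p$ are finite. Then, with $C=C(p)$,
$$\int\big(2K-|zK'|-CK^\sharp\big)\,d\mathfrak m\le\frac{2p}{p+1}\int\Phi v^{p+1}+2\varrho\int\Psi(\phi v)^p .$$

*Proof.* Put $w=\phi v$ and $V=\phi^{1-p}$. Then $V$ is convex and $|V'|\le\varepsilon V$.

For almost every $y$, each set $\{t:w^p(t,y)>\ell\}$ with $\ell>0$ is a disjoint union of bounded open intervals $I$. Let $\sum_I$ denote summation over these intervals followed by integration over $\ell$. Define $\sum_J$ in the same way at $y'$. Since $w=\ell^{1/p}$ on $\partial I$,
$$\sum_I\mathbf 1_I=w^p,\qquad \sum_I\frac{|I|}2\sum_{t\in\partial I}(w+\varrho)=\frac p{p+1}\int w^{p+1}dt+\varrho\int w^pdt. \tag{9}$$

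For $|z|<\rho$ we have $\phi(t)\phi(t')^{-p}\ge e^{-\varepsilon\rho}V(\bar t)$. Writing $K(z)=\int_{|z|}^\infty|K'|$, the hypothesis therefore gives
$$w(t,y)+\varrho\ge\int_Y\int_0^\infty|K'(\rho)|\,e^{-\varepsilon\rho}\sum_J\int_J\mathbf 1_{|z|<\rho}V(\bar t)\,dt'\,d\rho\,dy' .$$
Insert this in (9), integrate against $\Psi(y)$, and add the same inequality with $y$ and $y'$ exchanged. All terms are nonnegative. So the right side of the proposition is at least
$$\iint\int_0^\infty|K'(\rho)|\,\Big[\big(\Psi(y)\wedge\Psi(y')\big)e^{-\varepsilon\rho}\sum_{I,J}\mathcal B_\rho(I,J)\Big]\,d\rho\,dy\,dy'. \tag{10}$$

Let $\Omega(z)$ be the density of $\mathfrak m$ integrated over $\bar t$, with $z,y,y'$ fixed. The first identity in (9) shows that
$$\big(\Psi(y)\wedge\Psi(y')\big)\sum_{I,J}W(z)=e^{O(\varepsilon|z|)}\,\Omega(z).$$
Put $\lambda=1\wedge\varepsilon\rho$. The bracket in (10) is then at least
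$$(2-C\lambda)\int_{-\rho}^\rho\Omega-(1+C\lambda)\,\rho\,\big(\Omega(\rho)+\Omega(-\rho)\big).$$
For $\varepsilon\rho\le1$ this follows from Lemma 3. For $\varepsilon\rho>1$ it is trivial once $C\ge2$. Integrate and apply Fubini's theorem, noting that $K^\sharp\le K+|zK'|$. ∎

## 4. Bounded subcritical solutions

Set $q=p+\frac2{p+1}$, so that $q<p+1$, and write $|x|_1=\sum|x_i|$.

**Proposition 5.** Let $u$ be a bounded solution and let $h=e^{-|x|_1/2}f$. Then
$$\mathcal E_i(h)\le\frac{p-1}{p+1}\,\mathcal E(h)+C\|u\|_{q,\rm ul}^q\qquad(i=1,\dots,n). \tag{11}$$
Moreover,
$$\kappa\,\mathcal E(h)+\mathcal N(h)\le C\|u\|^q_{q,\rm ul},\qquad \int_{B_1}u^{p+1}\le C\mathcal E(h)+C\|u\|^q_{q,\rm ul}. \tag{12}$$

*Proof.* All errors will be controlled by the kernel
$$G^\flat=\int_0^\infty\mathbb E\big[(1\wedge|T_t|)^{1/2}g_{2T_t}\big]\,dt .$$
Let $\delta>0$. Bound $(1\wedge|T_t|)^{1/2}$ by $\delta+\delta^{-1}(1\wedge|T_t|)$ for $t\le\delta^2$, and by $1$ otherwise. With $\tilde u=u+\pi*u$, Lemmas 1 and 2 give
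$$G^\flat*f\le C\delta\,\tilde u+C\delta^{-2/(p-1)}.$$
Optimizing $\delta$ at each point yields $G^\flat*f\le C\tilde u^{2/(p+1)}$. By Minkowski's inequality,
$$\mathrm{Err}:=\int h\,(G^\flat*f)\le C\|\tilde u\|_{q,\rm ul}^q\le C\|u\|_{q,\rm ul}^q .$$

Apply Proposition 4 with $t=x_i$, $Y=\mathbb R^{n-1}$, $v=u$, $K=G$, $\varepsilon=1$, $\varrho=0$ and $\Phi=e^{-|x|_1}$. On almost every line, $G$ is a finite Laplace transform in $z_i^2>0$, so it has the required smoothness. The integrals are finite by (2), (4) and the boundedness of $u$.

For a single product Gaussian, one-dimensional calculus gives
$$(g_\tau)^\sharp+(1\wedge|z|)\big(g_\tau+|z_i\partial_ig_\tau|\big)\le C(1\wedge|\tau|)^{1/2}g_{2\tau}.$$
Averaging, we get $G^\sharp+(1\wedge|z|)(G+|z_i\partial_iG|)\le CG^\flat$.

Both $\Phi(x)$ and $\Phi(x)\wedge\Phi(x')$ differ from $\sqrt{\Phi(x)\Phi(x')}$ by at most $C\sqrt{\Phi(x)}\,(1\wedge|x-x'|)$. Consequently
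$$\int\Phi u^{p+1}=\iint\Phi(x)f(x)f(x')G(x-x')=\mathcal E(h)+O(\mathrm{Err}),$$
which gives the second inequality in (12). In the same way, Proposition 4 becomes
$$\mathcal E(h)+\mathcal E_i(h)\le\frac{2p}{p+1}\mathcal E(h)+C\,\mathrm{Err}.$$
This is (11). Dividing by $\sigma_i$ and summing gives the first inequality in (12). ∎

**Proof of (a) for bounded $u$.** Here $\kappa>0$ and $\mathcal N\ge0$. Applying (12) to all translates of $u$ gives
$$\|u\|_{p+1,\rm ul}^{p+1}\le C\|u\|_{q,\rm ul}^q\le C\|u\|_{p+1,\rm ul}^q .$$
Hence $\|u\|_{p+1,\rm ul}\le C$. The same bound holds for the rescalings of $u$ with $R\ge1$. Thus
$$\int_{D_RB_1}u^{p+1}\le CR^{\,Q-2\frac{p+1}{p-1}}\longrightarrow0\qquad(R\to\infty),$$
and $u=0$. ∎

## 5. Unbounded solutions

Let $\bar\sigma_i=\max\{s_k:b_{ki}>0\}$ and $\bar D_rx=(r^{1/\bar\sigma_i}x_i)_i$. Rescaling by $\bar D_r$ produces the coefficients $b_{ki}r^{2/s_k-2/\bar\sigma_i}$. As $r\to0$ they converge to an admissible matrix. The corresponding operator $\bar L$ has $\bar Q=\sum1/\bar\sigma_i\le Q$.

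**Lemma 6.** If $Lu=u^p$ has an unbounded solution, then $\bar LU=U^p$ has a nonzero bounded solution.

Since $p_c(\bar L)\ge p_c(L)$, this lemma completes the proof of (a). For (1) the inequality is strict, so the lemma also reduces (b) to bounded solutions.

*Proof.* We use the doubling method of [PQS], applied to a quantity that also controls the nonlocal tails.

*Step 1: a gain of integrability.* Let $1<\gamma<\gamma_0$, so that $\gamma'=\frac{\gamma}{\gamma-1}>p$. Suppose that (4) and (5) hold, and that $P_tf\le C_1t^{-\gamma}$ on a set $\mathcal O$ for all $t>0$. Constants in this step may depend on $C_1$ and $\gamma$.

On $\mathcal O$ we have $u\le\int_0^\theta P_rf\,dr+C\theta^{1-\gamma}$. Given $\ell>0$, choose $\theta$ so that the last term equals $\ell/2$. Then $\mathbf 1_{\mathcal O\cap\{u>\ell\}}\le\frac2\ell\int_0^\theta P_rf\,dr$. Applying $P_t$ gives
$$P_t\mathbf 1_{\mathcal O\cap\{u>\ell\}}\le1\wedge Ct^{-\gamma}\ell^{-\gamma'}\quad\text{on }\mathcal O. \tag{13}$$
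Integrating against $p\ell^{p-1}d\ell$ gives
$$P_t(f\mathbf 1_{\mathcal O})\le Ct^{-p(\gamma-1)}\quad\text{on }\mathcal O. \tag{14}$$

If $\mathcal O=\mathbb R^n$, we can iterate. Each step multiplies $\gamma_0-\gamma$ by $p$, and by (5) all intermediate exponents are also valid. After finitely many steps we reach an exponent less than $1$. Then $u=\int_0^\infty P_tf\,dt$ is bounded.

*Step 2: selection of points.* Fix $\gamma$ with $\max(1,\gamma_0-1)<\gamma<\gamma_0$, and set
$$\mathcal M(x)=\sup_{t>0}t^\gamma P_tf(x).$$
By (3) and (5), the contribution to $P_tf(x)$ from outside $B_1(x)$ is at most $Ct^{1-\gamma_0}$. Together with (5), this shows that $\mathcal M$ is locally bounded. By Step 1 it is unbounded.

Put $r(x)=\mathcal M(x)^{-1/(2\gamma_0-2\gamma)}$. Start at a point $x$ where $\mathcal M\ge j$. Whenever $x+\bar D_{r(x)}B_j$ contains a point where $\mathcal M>2\mathcal M(x)$, move to that point. The step lengths are summable, so local boundedness forces the process to stop.

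Rescale by $\bar D_{r(x)}$ at the final point. We obtain solutions $u_j$, for operators converging to $\bar L$, with
$$\mathcal M_j(0)=1,\qquad \mathcal M_j\le2\ \text{ on }B_j.$$

Choose $t_j$ with $t_j^\gamma P^j_{t_j}f_j(0)\ge\frac12$. By (14), (3) and (5),
$$P^j_tf_j(0)\le C\min\big\{t^{-p(\gamma-1)}+t^{1-\gamma_0},\ t^{-\gamma_0}\big\}.$$
So $t_j$ stays in a compact subset of $(0,\infty)$. By (4) and (2), $P^j_{t_j}u_j(0)\ge ct_jP^j_{t_j}f_j(0)\ge c$. The functions $P^j_{t_j}u_j$ are uniformly Lipschitz by (5). Hence $u_j\ge P^j_{t_j}u_j\ge c/2$ on a fixed ball.

*Step 3: the limit.* By (4), $\|u_j-P^j_tu_j\|_{1,\rm ul}\le Ct$. For fixed $t$, the functions $P^j_tu_j$ are uniformly bounded and uniformly Lipschitz. So a subsequence of $u_j$ converges in $L^1_{\rm loc}$ and almost everywhere to some $U\ne0$.

By (13) with $t=1$, the $f_j$ are locally uniformly integrable. Hence $f_j\to U^p$ in $L^1_{\rm loc}$. The mollifications of $u_j$ and $f_j$ converge boundedly, so the first identity in (4) passes to the limit.

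Fatou's lemma gives (5) for $U$, and also $\bar P_tU^p\le2t^{-\gamma}$ everywhere. Thus $U$ satisfies (4), and it is bounded by Step 1. Testing (4) and differentiating at $t=0$ shows that $U$ is a solution. ∎

## 6. The critical exponent for isotropic sums

Let $L$ be as in (1), and put $s=s_1<n/2$ and $p=p_s$. Suppose that $u\ne0$ is a bounded solution. Constants may now depend on $u$ and $L$. Put
$$\beta=\frac{n-2s}2=\frac n{p+1}=n-\beta p .$$

We first bound the energy on balls where $u$ is small. We then show that $u\to0$ at infinity, and finally reach a contradiction on the cylinder.

### 6.1. Preliminaries

Let $\Gamma=c_\Gamma|z|^{-2\beta}$ be the Green function of $a_1(-\Delta)^s$. We have
$$G(z)=\int_0^\infty(4\pi\tau)^{-n/2}e^{-|z|^2/4\tau}\,\mu(d\tau),$$
where $\mu$ has Laplace transform $1/\sum a_k\lambda^{s_k}$. Thus $\mu[0,\tau]\le C\tau^s$. By Karamata's theorem, $\mu[0,\tau]$ is asymptotic, as $\tau\to\infty$, to the corresponding function for $\Gamma$. Integration by parts in $\tau$ and dominated convergence give
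$$|G-\Gamma|+|z||\nabla(G-\Gamma)|\le\omega(|z|)\,\Gamma,\qquad\omega\text{ bounded},\quad\omega(\infty)=0. \tag{15}$$
Using also (2), (6) and the boundedness of $f$, we get
$$c\langle z\rangle^{-2\beta}\le G\le C|z|^{-2\beta},\qquad |z||\nabla G|\le CG,\qquad f(B_r(x))\le Cr^\beta\quad(r>0). \tag{16}$$

For $\lambda\ge1$, the function $\lambda^\beta u(x_0+\lambda x)$ solves the equation with Green function $\lambda^{2\beta}G(\lambda z)$. We call it a *critical rescaling* of $u$. The bounds (16) hold uniformly for all critical rescalings.

Next,
$$u\asymp\langle\cdot\rangle^{-2\beta}*f. \tag{17}$$
The lower bound follows from (16). For the upper bound, write $u\le\theta*u+C_\rho\langle\cdot\rangle^{-2\beta}*f$, where $\theta=\|u\|_\infty^{p-1}G\mathbf 1_{B_\rho}$. For small $\rho$ we have $\|\theta\|_1\le\frac12$ and $\theta*\langle\cdot\rangle^{-2\beta}\le\frac12\langle\cdot\rangle^{-2\beta}$. Iteration then proves (17).

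In particular, $u(y)\le C_Ru(x)$ whenever $|x-y|\le R$. It follows that $\Gamma*f\le Cu$.

**A localized Pohozaev identity.** Fix a smooth nonincreasing function $\chi_0$ with $\chi_0=1$ on $(-\infty,0]$ and $\chi_0=0$ on $[\log2,\infty)$. Put $\chi_r(x)=\chi_0(\log(|x|/r))$ and $\eta=\chi_r^2$. For a radial kernel $K$ and $z=x-y$, define
$$\mathcal R_K=\beta\big(\eta(x)+\eta(y)\big)K+\big(\eta(x)x-\eta(y)y\big)\cdot\nabla K-\chi_r(x)\chi_r(y)\big(2\beta K+z\cdot\nabla K\big).$$
Then $|\mathcal R_K|\le C(|K|+|z||\nabla K|)$. Moreover, $\mathcal R_K=0$ if both points lie in $B_r$ or both lie outside $B_{2r}$.

Compute $2\int\eta f\,(\beta u+x\cdot\nabla u)$ in two ways: by inserting $u=G*f$ and symmetrizing, and by integrating by parts. This gives
$$s\,\mathcal N(\chi_rf)+\iint f(x)f(y)\,\mathcal R_G=\frac2{p+1}\int|x\cdot\nabla\eta|\,u^{p+1}. \tag{18}$$
To justify the symmetrization, first replace $G$ by $\int_\varepsilon^{1/\varepsilon}H_t\,dt$. The limit exists by (2), since $\eta f$ is Lipschitz with compact support.

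Fix $\Lambda\ge2$ so large that $\mathcal R_G=\beta G+x\cdot\nabla G\ge\frac\beta2G$ whenever $|x|<r/\Lambda$ and $|y|>\Lambda r$. Put $A_r=\{r/\Lambda\le|x|\le\Lambda r\}$. Pairs with a point in $A_r$ contribute $O(\int_{A_r}u^{p+1})$ to both $\iint ff\,\mathcal R_G$ and $\iint ff\,G$. Since $\mathcal N\ge0$, (18) and (16) give, for $r\ge\Lambda$,
$$f(B_1)\int_{|y|>r}|y|^{-2\beta}f\le C\int_{A_r}u^{p+1}. \tag{19}$$
This holds uniformly for all critical rescalings.

### 6.2. Bounded energy where $u$ is small

**Lemma 7.** There are $\delta_0,C>0$ such that $\int_{B_R(x_0)}u^{p+1}\le C$ whenever $R\ge1$ and $u\le\delta_0$ on $B_{2R}(x_0)$.

*Proof.* Suppose not. Then there are balls $B^j$ of radii $R_j\ge1$ with $\sup_{2B^j}u\to0$ and $\int_{B^j}u^{p+1}\to\infty$.

*Step 1: blow-up.* Put $m_j=\inf_{2B^j}u$. By (16), $f(B^j)\le CR_j^{2\beta}m_j$. Hence $R_j^{2\beta}m_j\sup_{B^j}u\to\infty$.

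Let $x_j$ maximize $\operatorname{dist}(x,\partial(2B^j))^{2\beta}u(x)$ in $2B^j$, and let $2d_j$ be its distance to the boundary. Let $u_j$ be the critical rescaling at $x_j$ with $\lambda_j=u(x_j)^{-1/\beta}\to\infty$. With $\ell_j=d_j/\lambda_j$,
$$u_j(0)=1,\qquad u_j\le4^\beta\ \text{ on }B_{\ell_j},\qquad \ell_j^{2\beta}\inf_{B_{\ell_j}}u_j\to\infty. \tag{20}$$
In particular $\ell_j\to\infty$.

By (15), the rescaled kernels converge to $\Gamma$ in $L^1_{\rm loc}$. By (16), $\int_{|y|>r}|y|^{-2\beta}f_j\le Cr^{-\beta}$. So a subsequence of $u_j$ converges locally uniformly to a positive solution of $U=\Gamma*U^p$.

By the classification theorem of [CLO, Li], every positive continuous solution of this critical integral equation has the form $c_1(c_2+|x-\bar x|^2)^{-\beta}$ with $c_1,c_2>0$. Hence $U^p\in L^1$. The continuous functions
$$\Theta_j(r)=r^{2\beta}\int_{|y|>r}|y|^{-2\beta}f_j$$
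therefore converge locally uniformly to a function that tends to $0$ at infinity.

Fix a small $\vartheta>0$, and choose $r_0\ge2$ so that the limit function is below $\vartheta/2$ on $[r_0,\infty)$. Let $r_j$ be the largest $r\le\ell_j/(2\Lambda)$ such that $\Theta_j\le\vartheta$ on $[r_0,r]$. Then $r_j\to\infty$.

*Step 2: decay up to radius $r_j$.* Let $2\Lambda r_0\le r\le r_j$ and $A'=\{r/(2\Lambda)<|x|<2\Lambda r\}$. Summing over dyadic annuli gives
$$f_j(A')\le C\vartheta,\qquad f_j(B_r)\le C_{r_0}\log r .$$
Put $d(x)=\operatorname{dist}(x,\partial A')$ and $S=\sup_{A'}d^{2\beta}u_j$. Splitting the potential at $|x-y|=d(x)/2$ gives
$$S\le CS\,\sup_x\int_{A'}|x-y|^{-2\beta}u_j^{p-1}(y)\,dy+C\big(f_j(B_r)+\Theta_j(r)\big).$$

Split the integral at $|x-y|=\rho$, and use (20) on the inner part and Hölder's inequality on the outer part. The integral is then at most $C\rho^{2s}+C\vartheta^{1-1/p}\rho^{-2s/p}$, with $C$ independent of $\vartheta$ and $r_0$. For $\rho$ and then $\vartheta$ small, the first term on the right can be absorbed. We obtain
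$$u_j\le Cr^{-2\beta}\big(1+f_j(B_r)\big)\quad\text{on }A_r .$$

In particular $u_j(x)\le C|x|^{-2\beta}\log|x|$ for $2\Lambda r_0\le|x|\le r_j$. Since $2\beta p>n$, it follows that $f_j(B_{r_j})\le C$. Therefore
$$u_j\le Cr_j^{-2\beta}\quad\text{on }A_{r_j}.$$

*Step 3: contradiction.* Comparing the last bound with (20) gives $r_j/\ell_j\to0$. Hence $\Theta_j(r_j)=\vartheta$ for large $j$. Now (19) yields
$$c\,\vartheta\,r_j^{-2\beta}\le Cr_j^{\,n-2\beta(p+1)}=Cr_j^{-n}.$$
This is impossible, since $2\beta<n$ and $r_j\to\infty$. ∎

### 6.3. Decay

**Lemma 8.** We have $u(x)\to0$ as $|x|\to\infty$, and $\liminf_{r\to\infty}\mathcal N(\chi_rf)>0$.

*Proof.* Fix $0<\delta<\min(\delta_0,\sup u)$. Put
$$\Sigma=\{u>\delta\},\qquad \Sigma'=\{u>\delta/2\},\qquad M(R)=\sup_{x_0}|\Sigma'\cap B_R(x_0)| .$$
Let $R$ be large and dyadic, and let $a=n-\beta q\in(0,n)$. Put $h=e^{-|x-x_0|_1/2R}f$. The form $\mathcal N$ is invariant under critical rescaling, and $\kappa=0$. So (12) gives
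$$\mathcal N(h)\le CR^{-a}\sup_{x_1}\int_{B_R(x_1)}u^q. \tag{21}$$

*The left side.* Since $m\ge2$, the multiplier of $\mathcal N$ in (7) is at least $c\min(|\xi|^2,|\xi|^{-2})$. Hence
$$\mathcal N(h)\ge c_\zeta\|\zeta*h\|_2^2\qquad\text{for }\zeta\in C_c^\infty\text{ with }\textstyle\int\zeta=0.$$
Take $\zeta$ to be a very narrow mollifier minus a very wide one. Since $f$ is Lipschitz and $f(B_r(x))\le Cr^\beta$, we can arrange that $\zeta*f\ge c>0$ on $\Sigma'$. Applying the last display to $\chi_rf$ proves the second assertion of the lemma.

For large $R$ we also have $\zeta*h\ge c'>0$ on $\Sigma'\cap B_R(x_0)$. Therefore $\mathcal N(h)\ge c\,|\Sigma'\cap B_R(x_0)|$.

*The right side.* For dyadic $1\le\rho\le R$, cover the set
$$\{x\in B_R(x_1):2\rho<\operatorname{dist}(x,\Sigma)\le4\rho\}$$
by balls of radius $\rho$ with $\rho$-separated centres in that set. Since $u$ is Lipschitz, each concentric ball of radius $6\rho$ contains a fixed volume of $\Sigma'$. So the number of balls is at most $C\min\{M(R),(R/\rho)^n\}$. On each of them, Lemma 7 and Hölder's inequality give $\int u^q\le C\rho^a$.

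The part of $B_R(x_1)$ within distance $2$ of $\Sigma$ has measure at most $C\min\{M(R),R^n\}$. The part at distance greater than $2R$ from $\Sigma$ is covered by boundedly many balls of radius $R$ to which Lemma 7 applies. Therefore
$$R^{-a}\int_{B_R(x_1)}u^q\le C+C\sum_\rho\Big(\frac\rho R\Big)^a\min\Big\{M(R),\Big(\frac R\rho\Big)^n\Big\}\le C\big(1+M(R)\big)^{1-a/n}.$$

Thus (21) gives $M(R)\le C(1+M(R))^{1-a/n}$, and so $|\Sigma'|<\infty$. Since $u$ is Lipschitz, $\Sigma$ is bounded. As $\delta$ was arbitrary, $u\to0$. ∎

Lemmas 7 and 8 give
$$\sup_{r>0}\int_{r<|x|<2r}u^{p+1}<\infty. \tag{22}$$
By (17), for every $R$ we have $(\omega\Gamma)*f\le C\big(\sup_{\rho\ge R}\omega\big)u+C_Ru^p$. Hence
$$(\omega\Gamma)*f=o(u),\qquad \Gamma*f=(1+o(1))\,u\qquad(|x|\to\infty). \tag{23}$$

### 6.4. Reflection on the cylinder: proof of (b)

For $r=e^\tau$, define
$$\Pi(\tau)=\frac2{p+1}\int|x\cdot\nabla\eta|\,u^{p+1}-\iint ff\,\mathcal R_\Gamma .$$
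By (18), $\Pi(\tau)=s\,\mathcal N(\chi_rf)+\iint ff\,\mathcal R_{G-\Gamma}$.

The last integral is at most $C\iint_{|x|<2r,\,|y|>r}ff\,\omega\Gamma$ in absolute value. This quantity is bounded and tends to $0$ as $r\to\infty$. For $|y|>4r$ this follows from (16), and for $r<|y|<4r$ it follows from (22), (23) and $\Gamma*f\le Cu$. By Lemma 8, there is $c_0>0$ with
$$\Pi\ge-C\ \text{ on }\mathbb R,\qquad \Pi(\tau)\ge c_0\ \text{ for large }\tau. \tag{24}$$

Write $x=e^t\theta$ with $\theta\in\mathbb S^{n-1}$, and put $v=e^{\beta t}u$. Let $F=v^p(t,\theta)\,v^p(t',\theta')$ and $z=t-t'$. The kernel $\Gamma$ becomes
$$K_0(z,\theta,\theta')=e^{\beta(t+t')}\Gamma(x-y)=c_\Gamma\,(2\cosh z-2\theta\cdot\theta')^{-\beta}.$$
It is even in $z$ and decreasing in $|z|$. It satisfies
$$|zK_0'|\le C\langle z\rangle K_0,\qquad \int_{|z|}^\infty K_0\le CK_0,\qquad\text{and hence}\qquad K_0^\sharp\le C\varepsilon\langle z\rangle^2K_0 .$$

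The last term of $\mathcal R_\Gamma$ vanishes by homogeneity. With $\eta_0=\chi_0^2$, the change of variables gives
$$\Pi(\tau)=\frac2{p+1}\int|\eta_0'(t-\tau)|\,v^{p+1}-\iint|\eta_0(t-\tau)-\eta_0(t'-\tau)|\,|K_0'|\,F .$$

Uniformly in $j\in\mathbb Z$,
$$\int_{j<t<j+1}(v^{p+1}+v^p)+\iint_{j<t<j+1}\langle z\rangle^2K_0F\le C. \tag{25}$$
The first integral is bounded by (22). For the second, use $\Gamma*f\le Cu$ when $|z|\le1$, and the exponential decay of $K_0$ when $|z|>1$.

Let $0<\varepsilon<1$ and $\Phi(t)=e^{-\varepsilon|t-t_*|}$. Set
$$E_0=\int\Phi\,v^{p+1},\qquad E_1=\iint\Phi(t)\,|zK_0'|\,F .$$
By (25),
$$\varepsilon E_0+\varepsilon\iint\Phi(t)\langle z\rangle^2K_0F\le C. \tag{26}$$
From here on, $C$ is independent of $\varepsilon$ and $t_*$. We bound $\frac2{p+1}E_0-E_1$ from below and from above.

*Lower bound.* The integral $\int\Phi(\tau)|\eta_0'(t-\tau)|\,d\tau$ lies between $e^{-\varepsilon}\Phi(t)$ and $e^{\varepsilon}\Phi(t)$. Since $\eta_0$ is monotone, it follows that
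$$\int\Phi(\tau)\,|\eta_0(t-\tau)-\eta_0(t'-\tau)|\,d\tau\ge(1-\varepsilon\langle z\rangle)\,|z|\,\Phi(t).$$
By (24) and (26), for all sufficiently large $t_*$,
$$\frac{c_0}\varepsilon\le\int\Phi\,\Pi\,d\tau\le\frac2{p+1}E_0-E_1+C. \tag{27}$$

*Upper bound.* Let $\tilde v=\int K_0v^p=e^{\beta t}\,\Gamma*f$. We have $\tilde v\le Cv$ everywhere. By (23), there is $t_\varepsilon$ such that $|\tilde v-v|\le\varepsilon v$ for $t\ge t_\varepsilon$. So Proposition 4 applies with
$$Y=\mathbb S^{n-1},\qquad \Psi=1,\qquad K=(1-\varepsilon)K_0,\qquad \varrho=C\sup_{t\le t_\varepsilon}\phi v .$$

Let $t_*\to\infty$ with $\varepsilon$ fixed. Then $\varrho\to0$, while $\int(\phi v)^p\le C/\varepsilon$ by (25). Also
$$\iint\Phi(t)K_0F\ge(1-\varepsilon)E_0-o(1),\qquad (1-\varepsilon|z|)\Phi(t)\le\Phi(t)\wedge\Phi(t')\le\Phi(t).$$
Using (26) for the errors, Proposition 4 gives $2E_0-E_1\le\frac{2p}{p+1}E_0+C$ for large $t_*$. That is,
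$$\frac2{p+1}E_0-E_1\le C .$$
For small $\varepsilon$ this contradicts (27), which proves (b). ∎

## 7. Existence: proof of (c)

Let $\mathcal C$ be the cone of nonnegative bounded continuous functions that are even and nonincreasing in each $|x_i|$. For $R\ge1$, put
$$\chi=(1-|x|^2/R^2)_+,\qquad \mathcal Tu=G*(\chi u^p).$$
On the line, a convolution of symmetric nonincreasing functions is symmetric and nonincreasing. Hence $\mathcal T$ maps $\mathcal C$ into itself. It is continuous and compact because $G\in L^1+C_0$.

*Claim.* If $A>0$ is small, independently of $R$, then $\mathcal T$ has no fixed point with $0<\|u\|_\infty\le A$.

Suppose $u$ is such a fixed point, and put $h=\chi u^p$. Then $u$ is positive, and it is Lipschitz by the argument of Lemma 2. Let $Z=\sum\sigma_i^{-1}x_i\partial_i$. Symmetrizing as in (18) and integrating by parts gives
$$\mathcal N(h)+(2-Q)\,\mathcal E(h)=2\int h\,Zu=-\frac2{p+1}\int(Q\chi+Z\chi)\,u^{p+1}>-\frac{2Q}{p+1}\,\mathcal E(h).$$
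Thus $\mathcal N(h)>-\kappa\,\mathcal E(h)$. If $L$ is homogeneous, then $\mathcal N=0$ and $\kappa\le0$, which is a contradiction.

Otherwise $\kappa<0$. Each nonzero term of (8) has $s_k>\sigma_i$ and is at most $C|\xi_i|^{2s_k}$. So $Z\psi-2\psi$ is $O(\psi)$ everywhere and $o(\psi)$ at the origin. Hence $Z\psi-2\psi\le\frac{|\kappa|}2\psi+C\psi^2$. By (7),
$$\frac{|\kappa|}2\,\mathcal E(h)\le C\int h^2\le CA^{p-1}\,\mathcal E(h).$$
This is impossible for small $A$, and the claim follows.

Since $\|\mathcal Tu\|_\infty\le C_R\|u\|_\infty^p$, the fixed point index of $\mathcal T$ in $\mathcal C$ is $1$ on very small balls. Suppose that $u\ne\mathcal Tu+c$ for all constants $c\ge0$ and all $u\in\mathcal C$ of norm $A$. Then the index on the ball of radius $A$ is $0$ (see [A]). This produces a nonzero fixed point in that ball, contrary to the claim.

So there are $u_R\in\mathcal C$ and $c_R\ge0$ with $u_R=\mathcal Tu_R+c_R$ and $u_R(0)=\max u_R=A$. They satisfy
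$$u_R=P_tu_R+\int_0^tP_r(\chi u_R^p)\,dr.$$
As in Lemma 2, they are uniformly Lipschitz. Along a sequence $R\to\infty$ they converge locally uniformly to a function $u$ with $u(0)=\max u=A$ and $u=P_tu+\int_0^tP_ru^p\,dr$. This $u$ is a positive Lipschitz solution. ∎
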